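\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip$\bullet$ \emph{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\parindent=0pt
\parskip=3pt

\title[Stability of harmonic map strings]{Global stability of harmonic map strings for wave maps in three space dimensions}
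\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonconstant finite-energy harmonic map \(\R^2\to\mathbb S^2\), regarded as a static wave map on \(\R^{1+3}\), is globally nonlinearly stable under small, smooth, compactly supported perturbations. There is no symmetry assumption and no restriction on the degree. The solution stays \(O(\eps)\)-close to the harmonic map in \(C^1\) and converges uniformly to two travelling families of harmonic maps. The proof separates the one-dimensional waves carried by the string from the dispersive part of the solution by a change of unknown, and then integrates those waves along characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model problem and main result}

We write points of \(\R^{1+3}\) as \((t,x,z)\), with \(x\in\R\) and \(z=z_1+iz_2\in\R^2\). A wave map \(U:\R^{1+3}\to\mathbb S^2\subset\R^3\) is a solution of
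\begin{equation}\label{eq:wm}
 (\partial_t^2-\partial_x^2-\Delta_z)U=\bigl(|\nabla_{x,z}U|^2-|\partial_tU|^2\bigr)U,
 \qquad (U,\partial_tU)|_{t=0}=(U_0,U_1),
\end{equation}
where \(|U_0|=1\) and \(U_0\cdot U_1=0\).

Let \(Q:\R^2\to\mathbb S^2\) be a nonconstant harmonic map of finite energy. After a reflection of the target if necessary, \(\partial_2Q=Q\times\partial_1Q\), and \(Q\) is a rational function of \(z\) in a stereographic coordinate \cite{BP,EL}. The map \((t,x,z)\mapsto Q(z)\) solves \eqref{eq:wm}. Its energy is concentrated around the \(x\)-axis, so we call it a string. In degree one it is the Belavin--Polyakov soliton extended along a line.

\begin{theorem}\label{thm:main}
There is an integer \(N\) with the following property. For every \(Q\) as above and every \(R_0>0\) there is an \(\eps_0>0\) such that, if the data are smooth, agree with \((Q,0)\) for \(|(x,z)|\ge R_0\), and satisfy
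\[
 \|U_0-Q\|_{H^{N+4}(\R^3)}+\|U_1\|_{H^{N+3}(\R^3)}\le\eps\le\eps_0,
\]
then \eqref{eq:wm} has a unique global smooth solution. For \(t\ge0\),
\begin{align}
 |U-Q|+|\nabla_{t,x,z}(U-Q)|&\lesssim\eps,\label{eq:main1}\\
 |\partial_2U-U\times\partial_1U|&\lesssim\eps\,(1+t)^{-1}\log^2(2+t).\label{eq:main2}
\end{align}
Moreover, there are two continuous families \(Q_\pm(\lambda,\cdot)\), \(\lambda\in\R\), of harmonic maps with the same degree as \(Q\) such that
\begin{equation}\label{eq:main3}
 \sup_{\pm x\ge0,\ z\in\R^2}|U(t,x,z)-Q_\pm(t\mp x,z)|\lesssim\eps\,\bigl(\log(2+t)\bigr)^{-1/4}.
\end{equation}
Both families equal \(Q\) for \(\lambda\le-R_0\), and both converge uniformly to the same harmonic map \(Q_\infty\) as \(\lambda\to\infty\).
\end{theorem}

\begin{remark}[The asymptotic state]
Any smooth family of rational maps with parameter \(t-x\) or \(t+x\) is an exact wave map. Thus \eqref{eq:main3} describes two waves that leave the perturbed region at the speed of light, with the straight string \(Q_\infty\) between them. We do not claim that the rates in \eqref{eq:main2} and \eqref{eq:main3} are optimal.
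\end{remark}

\subsection{Relevant results}

In two space dimensions, harmonic maps are unstable under the wave map flow. C\^ote \cite{Cote} proved instability in the equivariant class. Finite-time blow-up by concentration of a harmonic map was obtained by Rodnianski--Sterbenz \cite{RoS}, Krieger--Schlag--Tataru \cite{KST} and Rapha\"el--Rodnianski \cite{RR}. Krieger--Miao--Schlag \cite{KMS} showed that some of these singularities persist without symmetry. On the positive side, Bejenaru--Krieger--Tataru \cite{BKT} found a stable set of codimension two for equivariant data, and Li \cite{Li} proved stability on the hyperbolic plane. For the heat flow, D\'avila--Van Steirteghem \cite{DvS} recently proved stability in degree one without symmetry.

In three space dimensions the equation is energy supercritical. Small data give global solutions \cite{Tao}, while large data can blow up \cite{Shatah,DM}. Global stability of large solutions is known for maps into a geodesic, by Sideris \cite{Sideris} and Abbrescia--Chen \cite{AC} (see also \cite{DW}). It is also known for certain co-rotational solutions, by Chiodaroli--Krieger \cite{CK} and Bonk--Donninger \cite{BD}. To our knowledge, the stability of harmonic map strings was open, even in degree one and under equivariant perturbations. Theorem~\ref{thm:main} shows that the planar instability disappears when the perturbation is localized along the string.

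The closest result for an extended soliton is Cuccagna's theorem \cite{Cu} on the planar \(\phi^4\) kink in \(\R^{1+3}\). There the modulation parameter is a decaying two-dimensional wave and the radiation is massive. For a string, the parameters are one-dimensional waves, which do not decay, and the radiation is massless. One-dimensional null-form systems were studied by Luli--Yang--Yu \cite{LYY}. We also draw on the recent work of Zhao \cite{Zhao} on a one-dimensional wave--Klein--Gordon system.

\subsection{Main difficulties and proof strategy}

A spectral decomposition in \(z\) turns the linearization of \eqref{eq:wm} into finitely many one-dimensional waves and a continuum of one-dimensional Klein--Gordon fields. The masses of these fields fill \((0,\infty)\). There are also zero-energy resonances, which for degree one include the scaling mode.

Following \cite{Zhao}, we work in hyperbolic coordinates in \((t,x)\), recover the non-decaying wave along characteristics, and allow only the top-order energy to grow. We also write the wave as a first-order system and change the dispersive unknown so that its harmful coupling to the wave disappears. These two steps have analogues in \cite{Zhao}. There the new unknown is \(e^{\phi/2}v\), where \(\phi\) is a potential for the wave. Here it is
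\[
 2e^{-\Phi}\,\db\zeta,\qquad \Phi=\log(1+|\zeta|^2),
\]
where \(\zeta\) is a stereographic coordinate of \(U\) and \(\Phi\) is the K\"ahler potential. Invariantly, this is the section \(q=\db U\). The use of \(q\) near harmonic maps is familiar from planar problems \cite{GKT,BKT}. If \(\psi_\pm\) are the null derivatives of \(U\) along the string, the equations are schematically
\[
 D_{\mp}\psi_\pm=Dq,\qquad (\Box_D+H)q=\psi_+\psi_-\,\partial U+\cdots,
\]
where \(H\) is a positive magnetic Schr\"odinger operator in \(z\). The source contains the product of waves moving in opposite directions. The first equation treats \(z\) as a parameter, so no modulation parameters are needed.

Two further arguments are required. First, we must control high derivatives although the natural vector fields do not annihilate \(Q\). We multiply these fields by \(T^{-15/16}\) at hyperbolic time \(T\). A weak local decay estimate for \(q\) then makes every commutator integrable. That estimate follows from a virial identity with a finite-rank correction, in the spirit of Mourre \cite{Mourre}.

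Second, \(U\) stays near \(Q\) only if \(Dq\) is integrable in \((t,x)\) near the string, and the resonances leave only logarithmic room for this. As in \cite{MTT}, we combine the flat fundamental solution in the far region with elliptic estimates in the near region. This shows that the strength \(m(t,x)\) of the source on the string satisfies an equation of the form
\[
 \log(\partial_t^2-\partial_x^2)\,m=\text{terms controlled by the bootstrap}.
\]
Inverting the logarithm gains a factor \((\log\tau)^{-1/2}\). The maximum principle transfers this gain to \(q\) and closes the bootstrap.

\subsection{Organization of the paper}

Section~\ref{sec:pre} contains the coordinates and the linear estimates. Section~\ref{sec:system} derives the equations for \(\psi_\pm\) and \(q\). The bootstrap assumptions and their direct consequences are in Section~\ref{sec:boot}, and the top-order estimate is in Section~\ref{sec:energy}. Section~\ref{sec:close} improves the pointwise bounds and proves Theorem~\ref{thm:main}.

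\section{Preliminaries}\label{sec:pre}

\subsection{Hyperbolic coordinates}

Set \(r=|z|\), \(\nabla=\nabla_z\), \(\Delta=\Delta_z\), \(\partial=\frac12(\partial_1-i\partial_2)\) and \(\jb\lambda=1+|\lambda|\). After scaling and a time translation, we may assume that \(|Q(z)-Q(\infty)|\le\frac1{10}\) for \(r\ge1\), and that the data are given at a time \(t_0\ge2\) and agree with \((Q,0)\) for \(|(x,z)|\ge t_0-1\). Then \(U=Q\) for \(t\ge t_0\) outside
\[
 \cK=\{t\ge1+|(x,z)|\}.
\]
We define
\[
 \alpha=t-x=\tau e^{-y},\qquad \beta=t+x=\tau e^{y},\qquad e_\pm=\partial_\tau\pm\tau^{-1}\partial_y .
\]
Thus \(\tau e_-=2\alpha\partial_\alpha\), \(\tau e_+=2\beta\partial_\beta\), and \(\Box=\Box_2-\Delta\), where
\[
 \Box_2=\partial_t^2-\partial_x^2=4\partial_\alpha\partial_\beta=\partial_\tau^2+\tau^{-1}\partial_\tau-\tau^{-2}\partial_y^2 .
\]
On \(\cK\) we have \(\alpha,\beta\ge1\), \(|y|\le\log\tau\) and \(\tau^2-r^2\ge t+|(x,z)|\ge\tau+r\). In particular \(\tau-r\ge1\) there, and \(\cK\cap\{\tau\le T\}\) is compact. We use the weights
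\[
 W=\frac1{\tau\jb{\tau-r}},\qquad \omega=\bigl(\jb{\log\alpha}\jb{\log\beta}\bigr)^{-5/4},\qquad s=\log(2+\tau).
\]
On \(\cK\) they satisfy \(W\approx(\tau^2-r^2)^{-1}\) and \(s^{-5/2}\lesssim\omega\le1\).

Fix \(\sigma=\frac{15}{16}\) and \(\gamma=\frac1{100}\). We choose a small absolute constant \(\delta>0\), and then \(N\) large in terms of \(\delta\). Constants \(C\) in exponents are independent of \(\delta\) and \(N\). Implicit constants may depend on \(Q\), \(t_0\), \(\delta\) and \(N\).

\subsection{Interpolation inequalities}

Let \(S=\tau\partial_\tau+z\cdot\nabla\) and \(\Theta=z_1\partial_2-z_2\partial_1\). On the slab \(\Sigma_T=\{T\le\tau\le2T\}\), \(T\ge2\), we use the vector fields
\[
 \cZ_T=\{T^{-\sigma}S,\ T^{-\sigma}\partial_y,\ T^{-\sigma}\Theta,\ T^{-\sigma}\partial_1,\ T^{-\sigma}\partial_2,\ \partial_\tau\}.
\]
Let \(f\) be a section of a bundle with a metric connection \(D\). We write \(D^I\) for a product of \(|I|\) operators \(D_Z\) with \(Z\in\cZ_T\), and set
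\[
 |f|_n=\sum_{|I|\le n}|D^If|,\qquad
 \|f\|^2=\frac1T\int_{\Sigma_T}|f|^2\jb{r/T}^{-4}\jb{y/T}^{-2}\,d\tau\,dy\,dz .
\]
The weight in this norm is comparable to \(1\) on \(\cK\), and \(\|1\|\lesssim T^{3/2}\). A positive function is \emph{admissible} if it changes by a bounded factor along unit segments of the integral curves of \(\cZ_T\). Powers of \(\tau\), \(\jb r\) and \(\jb{\tau-r}\) are admissible, as are their sums and products.

\begin{lemma}[Interpolation]\label{lem:interp}
Let \(\Omega_0,\dots,\Omega_k\) be admissible, and suppose \(|f_l|\le\Omega_l\) on \(\Sigma_T\) for \(1\le l\le k\). Then
\begin{equation}\label{eq:LK}
 |f_1|_j\lesssim\Omega_1\Bigl(\sup_{\Sigma_T}\Omega_1^{-1}|f_1|_n\Bigr)^{j/n},\qquad 0\le j\le n,
\end{equation}
and, for \(n_1+\dots+n_k\le n\),
\begin{equation}\label{eq:tame}
 \Bigl\|\Omega_0\prod_{l}|f_l|_{n_l}\Bigr\|\lesssim\sum_{l}\Bigl\|\Omega_0\,|f_l|_n\prod_{i\ge1,\,i\ne l}\Omega_i\Bigr\| .
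\end{equation}
\end{lemma}

\begin{proof}
The argument is that of Hamilton \cite{Ham}. Cut each integral curve of \(Z\) in \(\Sigma_T\) into segments of parameter length between \(1\) and \(2\). On a segment, \(D_Z\) is the ordinary derivative in a parallel frame, and
\[
 \|f'\|_{L^\rho}^2\lesssim\|f\|_{L^{\rho_1}}\bigl(\|f\|_{L^{\rho_2}}+\|f''\|_{L^{\rho_2}}\bigr),\qquad \tfrac2\rho=\tfrac1{\rho_1}+\tfrac1{\rho_2}.
\]
The weights and the volume element vary by bounded factors along a segment.

We may assume \(\sum n_l=n\). Let \(\mu\) be \((\Omega_0\cdots\Omega_k)^2\) times the measure that defines \(\|\cdot\|\), and let \(a_j\) be the norm of \(\Omega_l^{-1}|f_l|_j\) in \(L^{2n/j}(\mu)\). Summing over the segments by H\"older's inequality gives \(a_j^2\lesssim a_{j-1}a_{j+1}\). Since \(a_0\le1\), it follows that \(a_j\lesssim a_n^{j/n}\). The inequalities of H\"older and Young now give \eqref{eq:tame}. The same argument with all exponents equal to \(\infty\) gives \eqref{eq:LK}.
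\end{proof}

\subsection{Estimates for the flat wave operator}

For \(h(\alpha,\beta)\) supported in \(\{\alpha,\beta\ge1\}\) and \(d>0\), set
\[
 G_dh(\alpha,\beta)=\int_0^\infty h\Bigl(\alpha-k,\beta-\frac{d^2}k\Bigr)\frac{dk}k .
\]
If \(g\) is smooth and supported in \(\cK\), and \(\Box g=\cR\), then Kirchhoff's formula reads
\begin{equation}\label{eq:kirch}
 g(\cdot,z)=\frac1{4\pi}\int_{\R^2}G_{|z-z'|}\cR(\cdot,z')\,dz'.
\end{equation}

\begin{lemma}[Pointwise bounds]\label{lem:green}
Suppose that \(\cR\) is supported in \(\cK\) and \(|\cR|\le\jb r^{-2}W\). Then, with \(d=|z-z'|\),
\begin{equation}\label{eq:green}
 \int d^{-j}G_d|\cR|(\cdot,z')\,dz'\lesssim s^2\jb r^{-j}W,\qquad j=0,1.
\end{equation}
In the setting of \eqref{eq:kirch}, it follows that
\begin{equation}\label{eq:green2}
 |g|\lesssim s^2W,\qquad \Bigl|\int_0^\beta\partial g\,d\beta'\Bigr|\lesssim s^2\beta\jb r^{-1}W .
\end{equation}
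\end{lemma}

\begin{proof}
\step{The integral along a hyperbola.}
We may assume that the point lies in \(\cK\). Put \(\rho^2=\tau^2-r^2\) and \(r'=|z'|\). On the curve of integration in \(G_d\), the hyperbolic time satisfies \(\tau'^2=\tau^2+d^2-2\tau d\cosh u\), where \(|du|=dk/k\). Set \(\xi=\tau'^2-r'^2\) and \(L_\pm=(\tau\pm d)^2-r'^2\). The integral vanishes unless \(d+r'<\tau\), and in that case
\[
 G_d|\cR|\lesssim\jb{r'}^{-2}\int_1^{L_-}\frac{d\xi}{\xi\sqrt{(L_--\xi)(L_+-\xi)}}
 \lesssim\frac{\log(2+\tau+\tau/d)}{\jb{r'}^2\sqrt{L_-L_+}} .
\]
For the last step, split the integral at \(L_-/2\) and use \(L_+-L_-=4\tau d\).

\step{The integral in \(z'\).}
If \(\theta\) is the angle between \(z\) and \(z'\), then
\[
 L_-L_+=(\rho^2+2rr'\cos\theta)^2-4\tau^2r'^2\ge\rho^4\Bigl(1-\frac{r'}{r_*}\Bigr),\qquad r_*=\frac{\rho^2}{2(\tau-r\cos\theta)}\in[\tfrac12,\tau].
\]
Polar coordinates centered at \(0\) therefore bound the contribution of \(d\ge\jb r/2\) by \(s^2\jb r^{-j}\rho^{-2}\). If \(d\le\jb r/2\), then \(\jb{r'}\approx\jb r\). Since \(L_-L_+\) is symmetric in \(d\) and \(r'\), polar coordinates centered at \(z\) bound this contribution by \(s\jb r^{-j}\rho^{-2}\). This proves \eqref{eq:green} and the bound for \(g\).

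\step{The derivative.}
With \(z''=z-z'\), an integration by parts in \(z''\) at fixed \(k\) gives
\[
 \partial g=-\frac1{4\pi}\,\partial_\beta\iint\frac{\bar z''}{k}\,\cR\Bigl(\alpha-k,\beta-\frac{d^2}{k},z-z''\Bigr)\frac{dk}k\,dz''.
\]
On the support of the integrand, \(d/k\le\beta/d\). Apply \eqref{eq:green} with \(j=1\).
\end{proof}

For \(0<\theta<1\), let
\[
 \partial_\alpha^\theta h(\alpha)=\frac{\theta}{\Gamma(1-\theta)}\int_0^\infty\frac{h(\alpha)-h(\alpha-k)}{k^{1+\theta}}\,dk .
\]
Set \(J^\theta=\partial_\alpha^\theta\partial_\beta^\theta\) and \(\Lambda=-\log\partial_\alpha-\log\partial_\beta\). For every \(k_0>0\),
\begin{equation}\label{eq:log}
 -\log\partial_\alpha\,h=\int_{k_0}^\infty h(\alpha-k)\frac{dk}k+(\log k_0+c_E)h+\int_0^{k_0}\bigl(h(\alpha-k)-h(\alpha)\bigr)\frac{dk}k,
\end{equation}
where \(c_E\) is Euler's constant. These operators involve only smaller values of \(\alpha\) and \(\beta\). The Laplace transform shows that \(\frac{d}{d\theta}J^\theta=-J^\theta\Lambda\). Below, \(Y\) stands for \(\alpha\partial_\alpha\) or \(\beta\partial_\beta\).

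\begin{lemma}[The logarithm of the wave operator]\label{lem:log}
Let \(h\) and \(m\) be smooth and supported in \(\{\alpha,\beta\ge1\}\).
\begin{enumerate}
\item Suppose that \(|h|\le B/(\alpha'\beta')\) and \(|Yh|\le B'/(\alpha'\beta')\) at all points with \(\alpha'\le\alpha\) and \(\beta'\le\beta\). Then at \((\alpha,\beta)\), for \(0<d\le\tau/2\),
\begin{align}
 |\Lambda h-G_dh-(\log d^2+2c_E)h|&\lesssim B'd\,\tau^{-3}\log(2+\tau+\tau/d),\label{eq:log1}\\
 |\Lambda h|&\lesssim B\tau^{-2}\log(2+\tau+B'/B).\label{eq:log2}
\end{align}
\item Suppose that, for \(\tau\le T^*\),
\[
 |m|\le B\tau^{-2+\frac1{1000}},\quad |Ym|\le B\tau^{-\frac{21}{20}},\quad |Y^2m|\le B,\quad |\Lambda m|\le B\tau^{-2}\omega .
\]
Then \(|m|\lesssim Bs^{-1/2}\tau^{-2}\omega\) for \(\tau\le T^*\).
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Proof of (i).}
Split \(G_dh\) at \(k_0=d\alpha/\tau\). For \(k\ge k_0\) we have \(d^2/k\le d\beta/\tau\). Dropping the shift in \(\beta\) therefore costs at most
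\[
 CB'\frac{d}{\tau\beta}\int_{k_0\le k\le\alpha-1}\frac{dk}{k(\alpha-k)},
\]
which is bounded by the right side of \eqref{eq:log1}. The last integral in \eqref{eq:log} is \(O(B'd\tau^{-3})\). The range \(k\le k_0\) is treated in the same way in the variable \(d^2/k\), whose lower limit is \(k_0'=d\beta/\tau\). Since \(k_0k_0'=d^2\), we obtain \eqref{eq:log1}. The same splitting gives \(|G_dh|\lesssim B\tau^{-2}\log(2+\tau+\tau/d)\). The choice \(d=(2+B'/B)^{-1}\) then yields \eqref{eq:log2}.

\step{A formula for \(m\).}
Put \(h=\Lambda m\). Then
\begin{equation}\label{eq:inv}
 m=J^{1/4}m+\int_0^{1/4}J^\theta h\,d\theta .
\end{equation}
Since \(Y\Lambda=\Lambda Y+1\), estimate \eqref{eq:log2} gives \(|Yh|\lesssim Bs\tau^{-21/20}\). Let \(\Delta_\xi\) and \(\Delta'_{\xi'}\) be the differences associated with \(\alpha\mapsto(1-\xi)\alpha\) and \(\beta\mapsto(1-\xi')\beta\). Then
\[
 J^\theta h=\tau^{-2\theta}\iint\Delta_\xi\Delta'_{\xi'}h\,d\nu(\xi)\,d\nu(\xi'),\qquad d\nu=\frac{\theta\,\xi^{-1-\theta}}{\Gamma(1-\theta)}\,d\xi .
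\]

\step{Small increments.}
Let \(\lambda=\frac12\tau^{-39/40}\). For \(\xi\le\min(\lambda,\xi')\), the bound on \(Yh\) gives
\[
 |\Delta_\xi\Delta'_{\xi'}h|\lesssim Bs\tau^{-21/20}\xi\Bigl(1+\frac{\mathbf 1_{(1-\xi')\beta\ge1}}{1-\xi'}\Bigr).
\]
This region and the symmetric one contribute at most
\[
 CBs^2\tau^{-21/20-2\theta}\lambda^{1-2\theta}\lesssim Bs^2\tau^{-2-1/40}.
\]

\step{Large increments.}
For \(\xi,\xi'\ge\lambda\) we take absolute values. Let \(h_0(\alpha)=\alpha^{-1}\jb{\log\alpha}^{-5/4}\mathbf 1_{\alpha\ge1}\), which is integrable. Then
\[
 \int_\lambda^\infty\bigl(h_0(\alpha)+h_0((1-\xi)\alpha)\bigr)d\nu\lesssim\alpha^{-1}\bigl(\lambda^{-\theta}\jb{\log\alpha}^{-5/4}+\theta\bigr).
\]
Hence this region contributes at most
\[
 CB\tau^{-2-\theta/20}\bigl(\jb{\log\alpha}^{-5/4}+\theta\bigr)\bigl(\jb{\log\beta}^{-5/4}+\theta\bigr).
\]
Since \(\jb{\log\alpha}+\jb{\log\beta}\lesssim s\), the integral of this bound in \(\theta\) is
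\[
 \lesssim B\tau^{-2}\omega\,(s^{-1}+s^{-3/4}+s^{-1/2}).
\]
The same splitting applied to \(m\) gives \(|J^{1/4}m|\lesssim Bs^2\tau^{-2-\frac1{80}+\frac1{1000}}\). Now use \eqref{eq:inv}.
\end{proof}

\section{The coupled system in hyperbolic coordinates}\label{sec:system}

\subsection{The first-order system}

The bundle \(U^*T\mathbb S^2\) is a Hermitian line bundle with complex structure \(U\times{}\) and pullback connection \(D\). We write \(\psi_V=dU(V)\), extended complex linearly in \(V\), and set
\[
 p=\psi_\partial,\qquad q=\psi_{\db},\qquad \psi_\pm=\psi_{e_\pm},\qquad \Psi=(\psi_+,\psi_-,q).
\]
Then \(2|q|=|\partial_2U-U\times\partial_1U|\), and \(\Psi=0\) outside \(\cK\). In a holomorphic stereographic coordinate \(\zeta\), the section \(\psi_V\) is represented by \(V\zeta\), and
\[
 \jb{\eta,\eta'}=\frac{4\eta\bar\eta'}{(1+|\zeta|^2)^2},\qquad D_V=V-\kappa\,V\zeta,\qquad \kappa=\frac{2\bar\zeta}{1+|\zeta|^2}.
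\]
We only use charts in which \(|\zeta|\lesssim1\), and there we identify sections with their representatives. These formulas give
\begin{equation}\label{eq:struct}
\begin{aligned}
 &D_V\psi_{V'}-D_{V'}\psi_V=\psi_{[V,V']},\\
 &F(V,V'):=[D_V,D_{V'}]-D_{[V,V']}=\tfrac12\bigl(\jb{\psi_V,\psi_{\bar V'}}-\jb{\psi_{V'},\psi_{\bar V}}\bigr).
\end{aligned}
\end{equation}
The symbol \(*\) denotes products formed from the Hermitian metric with constant coefficients. They obey the Leibniz rule.

\begin{lemma}[First-order system]
A wave map satisfies
\begin{equation}\label{eq:weyl}
 (D_{e_\mp}+\tau^{-1})\psi_\pm=4D_\partial q,\qquad D_{e_\pm}q=D_{\db}\psi_\pm .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:struct}, equation \eqref{eq:wm} is equivalent to
\begin{equation}\label{eq:transport}
 D_\beta\psi_\alpha=D_\alpha\psi_\beta=D_\partial q,
\end{equation}
where \(\psi_\alpha=\psi_{\partial_\alpha}\) and \(\psi_\beta=\psi_{\partial_\beta}\). Substituting \(\psi_-=2e^{-y}\psi_\alpha\) and \(\psi_+=2e^y\psi_\beta\) gives the first equation. The second is \eqref{eq:struct} for the commuting fields \(e_\pm\) and \(\db\).
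\end{proof}

\subsection{The equation for the dispersive unknown}

Set
\[
 \Box_D=D_\tau^2+\tau^{-1}D_\tau-\tau^{-2}D_y^2,\qquad H=-D_1^2-D_2^2+|p|^2,
\]
and let \(Q_0(f,h)=\frac12(f_\alpha h_\beta+f_\beta h_\alpha-\partial f\,\db h-\db f\,\partial h)\).

\begin{lemma}[Second-order equations]
We have
\begin{equation}\label{eq:q}
 (\Box_D+H)q=\psi_+*\psi_-*p+\psi_+*\psi_-*q+|q|^2q .
\end{equation}
In a chart, with \(\cN=\kappa Q_0(\zeta,\zeta)=\kappa(\frac14\psi_+\psi_--pq)\),
\begin{equation}\label{eq:chart}
 \partial_\beta\zeta_\alpha=\partial q+\cN,\qquad
 \Box q=4\db\cN=4(\db\kappa)Q_0(\zeta,\zeta)+8\kappa Q_0(\zeta,q).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:struct} and \eqref{eq:transport},
\[
 D_\beta D_\alpha q=D_\beta D_{\db}\psi_\alpha=D_{\db}D_\partial q+F(\partial_\beta,\db)\psi_\alpha .
\]
Also \(4D_{\db}D_\partial=-H+|q|^2\) and \(\Box_D=4D_\beta D_\alpha+2F(\partial_\alpha,\partial_\beta)\). This proves \eqref{eq:q}. The first identity in \eqref{eq:chart} is \eqref{eq:transport} written in the chart, and the second is its \(\db\)-derivative.
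\end{proof}

\subsection{The transverse operator}

Let \(p_Q\) and \(H_Q\) denote \(p\) and \(H\) for \(U=Q\). The curvature and the potential of \(H_Q\) are smooth and \(O(\jb r^{-4})\). We use the following special case of the main theorem of \cite{AHK}: a magnetic Schr\"odinger operator on \(\R^2\) whose magnetic field and potential are smooth and \(o(1/r)\) has no positive eigenvalue. Since \(H_Q\ge0\) and \(p_Q\not\equiv0\), it follows that \(H_Q\) has no eigenvalues at all.

\begin{lemma}\label{lem:HQ}
\begin{enumerate}
\item For all \(L,\theta>0\) there is an operator \(\cA=i\sum_j\lambda_j(\cdot,\varphi_j)\varphi_j\), with finitely many real \(\lambda_j\) and sections \(\varphi_j\in C_c^\infty\), such that
\[
 \int_{r\le L}|\eta|^2dz\le\theta\,(H_Q\eta,\eta)+\re(H_Q\eta,\cA\eta)\qquad\text{for all }\eta\in C_c^\infty .
\]
Here \((\cdot,\cdot)\) is the inner product of \(L^2(\R^2)\).
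\item Let \(0\le V_0\in C_c^\infty(\R^2)\), \(V_0\not\equiv0\). There is a function \(h\approx\log(2+r)\) such that \((-\Delta+V_0)h\ge\jb r^{-3}\).
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Proof of (i).}
We have \(|\nabla|\eta||\le|D_z\eta|\), where \(D_z=(D_1,D_2)\), and \(|p_Q|>0\) on some disc. Hence \((H_Q\eta,\eta)\) controls the \(H^1\) norm of \(\eta\) on every bounded set, and \(K=H_Q^{-1/2}\mathbf 1_{r\le L}H_Q^{-1/2}\) is compact. Choose the spectral projection \(\Pi\) of a compact interval in \((0,\infty)\) so that \(K'=\Pi K\Pi\) is within \(\theta/4\) of \(K\) in norm.

Let \(K'(u)=e^{iuH_Q}K'e^{-iuH_Q}\). Since \(H_Q\) has no eigenvalues, the RAGE theorem \cite{RS} gives \(\|\frac1n\int_0^nK'(u)\,du\|\le\theta/4\) for large \(n\). Moreover,
\[
 K'=\frac1n\int_0^nK'(u)\,du-i[H_Q,B],\qquad B=\int_0^n\Bigl(1-\frac un\Bigr)K'(u)\,du .
\]
The operator \(B=\Pi B\Pi\) is compact and self-adjoint. We replace it by a finite-rank operator with the same properties, changing the commutator by at most \(\theta/4\). Multiplying by \(H_Q^{1/2}\) on both sides proves the inequality with \(3\theta/4\) in place of \(\theta\), and with \(\varphi_j\) in the range of \(\Pi\).

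Relative to \((H_Q\eta,\eta)\), the form \(\re(H_Q\eta,\cA\eta)\) is continuous in \(\varphi_j\) for the norm \(\|H_Q^{-1/2}\varphi\|_2+\|H_Q^{1/2}\varphi\|_2\). Approximate \(H_Q^{-1}\varphi_j\) by \(C_c^\infty\) sections in the graph norm of \(H_Q^2\), and apply \(H_Q\) to the approximations. This gives (i).

\step{Proof of (ii).}
Choose \(c\) so that \(\jb r^{-3}-cV_0\) has negative integral. The logarithmic potential \(h_1\) solving \(-\Delta h_1=\jb r^{-3}-cV_0\) equals \(b\log(2+r)+O(1)\) with \(b>0\). Take \(h=h_1+c'\) with \(c'\) so large that \(h\ge c\).
\end{proof}

\section{Bootstrap estimates}\label{sec:boot}

\subsection{Energy norms}

Let \(\psi_\pm^I=D^I\psi_\pm\). We define \(q^I\) in the same way, except that \(T^{-\sigma}D_\Theta\) is replaced by \(T^{-\sigma}(D_\Theta-i)\). For \(\tau\in[T,2T]\), set
\[
 E_T(\tau)^2=\sum_{|I|\le N}\int\bigl(|\psi_+^I|^2+|\psi_-^I|^2+8|q^I|^2\bigr)\,dy\,dz .
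\]
Since \(T\) enters each term only through a nonpositive power, \(E_T(T)\le E_{T/2}(T)\).

\subsection{Bootstrap assumptions and pointwise bounds}

Fix \(\tau_0\ge t_0\) with \(\tau_0^\gamma\ge4\). Let \(\eps_1=C_1\eps\), where \(C_1\ge1\) is chosen later and \(\eps_1\) is small. Suppose that the solution is smooth for \(\tau\le T^*\) and that, on \(\cK\cap\{\tau_0\le\tau\le T^*\}\),
\begin{gather}
 |U-Q|\le\tfrac1{10},\qquad |q|+|D_zq|\le\eps_1\tau^\delta W,\qquad |\psi_\pm|\le\frac{\eps_1\tau^\delta}{\jb r\jb{\tau-r}},\label{eq:B1}\\
 |q|+\jb r|D_zq|\le\eps_1\jb r^{1/4}\tau^{-2}\omega\qquad\text{for }r\le\tau^\gamma,\label{eq:B2}\\
 E_T(\tau)\le M:=\eps_1T^2\qquad\text{for }\tau_0\le T\le T^*/2,\quad \tau\in[T,2T].\label{eq:B3}
\end{gather}
Implicit constants will be independent of \(C_1\), \(\eps\), \(T\) and \(T^*\).

Since \(Q\) is a smooth global solution, Cauchy stability shows that \(U-Q\) is \(O(\eps)\) in \(C^{N+2}\) on any fixed bounded time interval when \(\eps\) is small. All pointwise estimates below therefore hold on the compact set \(\cK\cap\{t\ge t_0,\ \tau\le2\tau_0\}\). For larger \(\tau\), pointwise norms \(|\cdot|_n\) are taken with \(T=\tau/2\) unless a slab is specified.

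For \(r\ge1\) we use the chart centered at \(Q(\infty)\). In it, \(Q\) is a holomorphic function \(\zeta_Q=O(1/r)\). We fix a smooth function \(\chi(r)\) that vanishes for \(r\le\frac32\) and equals \(1\) for \(r\ge2\).

\begin{proposition}[Bounds along characteristics]\label{prop:char}
For \(r\le\tau/2\),
\begin{equation}\label{eq:psi}
 \tau|\psi_-|\lesssim\eps_1\jb r^{-3/4}\jb{\log\alpha}^{-5/4},\qquad
 \tau|\psi_+|\lesssim\eps_1\jb r^{-3/4}\jb{\log\beta}^{-5/4}.
\end{equation}
Everywhere,
\begin{equation}\label{eq:close}
 |U-Q|\lesssim\eps_1\bigl(\jb r^{-1}+\tau^{-1+2\delta}\bigr),\qquad
 |\nabla(U-Q)|\lesssim\eps_1\bigl(\jb r^{-2}+\tau^{2\delta}W\bigr).
\end{equation}
\end{proposition}

\begin{proof}
\step{Bounds for \(\psi_\pm\).}
Let \(\tau_1=\max(r^{1/\gamma},\tau_0)\). If \(\tau\le\tau_1\), then \(\tau|\psi_-|\lesssim\eps_1\tau_1^\delta\jb r^{-1}\) by \eqref{eq:B1}, and \(\jb{\log\alpha}\lesssim\log(2+r)\). This gives \eqref{eq:psi}. If \(\tau>\tau_1\), follow the line with \((\alpha,z)\) fixed backwards until it reaches \(\tau=\tau_1\) or leaves \(\cK\). Along it, \eqref{eq:transport} and \eqref{eq:B2} give
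\[
 \bigl|\partial_\beta|\alpha\psi_\alpha|\bigr|\lesssim\eps_1\jb r^{-3/4}\beta^{-1}\omega .
\]
Integrate, and use \(\tau|\psi_-|=2\alpha|\psi_\alpha|\). The bound for \(\psi_+\) is symmetric.

\step{Bounds for \(r\le3\).}
Integrating \eqref{eq:psi} in \(\alpha\) gives \(|U-Q|\lesssim\eps_1\) for \(r\le4\). On any disc of small fixed radius, \(U\) and \(Q\) lie in a common chart, in which \(\db(\zeta-\zeta_Q)=q\). The Calder\'on--Zygmund estimate first bounds \(\zeta-\zeta_Q\) in \(W^{1,4}\). Since \(\nabla q=D_zq+\kappa q\nabla\zeta\), a second application gives
\[
 \|U-Q\|_{C^{1,1/2}}\lesssim\sup\bigl(|U-Q|+|q|+|D_zq|\bigr),
\]
with the supremum taken over a slightly larger disc. This proves \eqref{eq:close} for \(r\le3\), and it shows that \(|\nabla U|\lesssim1\) everywhere.

\step{Bounds for \(r\ge3\).}
The function \(f=\chi(\zeta-\zeta_Q)\) has compact support in \(z\), so it is the Cauchy transform of \(\db f=\chi q+(\zeta-\zeta_Q)\db\chi\). The second term contributes \(O(\eps_1\jb r^{-1})\) to \(f\) and \(O(\eps_1\jb r^{-2})\) to \(\nabla f\). For the first term, use \(|q|+|\nabla q|\lesssim\eps_1\tau^\delta W\) together with
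\[
 \int_{r'\le\tau}\frac{W(z')}{|z-z'|}\,dz'\lesssim\frac{s^2}\tau,\qquad
 \int_{r'\le\tau}\frac{W(z')}{\jb{|z-z'|}^{2}}\,dz'\lesssim sW(z).
\]
Both inequalities follow by integrating first in the angle.
\end{proof}

\subsection{Bounds for higher derivatives}

We now work on a slab \(\Sigma_T\) with \(\tau_0\le T\le T^*/2\), and set \(w=\jb r^{-2}+T^{-1}\). By \eqref{eq:B1} and \eqref{eq:close}, for \(Z\in\cZ_T\),
\begin{equation}\label{eq:sup}
 |\Psi|\lesssim\eps_1T^{-1+\delta},\qquad |\nabla U|\lesssim\jb r^{-2}+T^{-1+2\delta},\qquad |\psi_Z|\lesssim T^{-\sigma+2\delta}.
\end{equation}
The letter \(e\) denotes any of the frame fields \(\partial_\tau,\tau^{-1}\partial_y,\partial_1,\partial_2\). The first two are bounded multiples of fields in \(\cZ_T\). Each commutator \([Z,e]\) is a combination of frame fields with coefficients \(O(T^{-\sigma})\). Hence \eqref{eq:struct} gives
\begin{equation}\label{eq:comm}
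 D^ID_e\eta-D_eD^I\eta=\sum_{|J|<|I|}O(T^{-\sigma})D_{e'}D^J\eta+\sum O(1)\,D^{I_1}\psi_Z*D^{I_2}\psi_{e'}*D^{I_3}\eta,
\end{equation}
where \(|I_1|+|I_2|+|I_3|<|I|\). With \(\partial\) or \(\db\) in place of \(e\), the first sum involves only that same field. Integration by parts in \(z\) and \(|F(\partial,\db)|\lesssim|\nabla U|^2\) also give
\begin{equation}\label{eq:boch}
 \|D_z\eta\|\lesssim\min\bigl(\|D_\partial\eta\|,\|D_{\db}\eta\|\bigr)+T^{2\delta}\|w\eta\| .
\end{equation}
For compactly supported \(\eta\), the same argument at a fixed time bounds \(D_z\eta\) in \(L^2\) by \(D_\partial\eta\) and \(\eta\).

A \emph{cubic term of order \(n\)} is an expression
\[
 \cT=O(1)\,D^{I_1}\psi_Z*D^{I_2}\varphi*D^{I_3}\varphi',\qquad |I_1|+|I_2|+|I_3|\le n,
\]
with \(\varphi\in\{\psi_\pm,p,q\}\) and \(\varphi'\in\{\psi_\pm,q\}\). Its coefficient is required to have bounded \(\cZ_T\)-derivatives.

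\begin{lemma}[Sobolev bounds]\label{lem:sob}
We have
\begin{equation}\label{eq:ptop}
 \||p|_N\|+\||\psi_Z|_N\|\lesssim T^{17/8+C\delta}.
\end{equation}
Cubic terms of order \(N\) satisfy the first of the following bounds, and those of order \(N-1\) satisfy both:
\begin{equation}\label{eq:cubic}
 \|w^{-1}\cT\|\lesssim T^{-13/16+C\delta}M,\qquad \sup_\tau\|\cT(\tau)\|_{L^2(dy\,dz)}\lesssim T^{-5/16+C\delta}M .
\end{equation}
\end{lemma}

\begin{proof}
\step{Bounds for \(p\) and \(\psi_Z\).}
Let \(P_n=\||p|_n\|\). Outside \(\cK\), the derivatives of \(p\) and \(\psi_Z\) are bounded and contribute \(O(T^{3/2})\) to the norms. On \(\cK\) we have \(\jb rw\lesssim1\) and
\[
 |\psi_Z|_n\lesssim T^{1-\sigma}|\Psi|_n+T^{-\sigma}\jb r|p|_n .
\]
Since \(M\le T^2\), it follows that
\[
 \|w|\psi_Z|_n\|\lesssim T^{33/16}+T^{-\sigma}P_n,\qquad \||\psi_Z|_n\|\lesssim T^{1/16}(T^2+P_n).
\]
By \eqref{eq:struct},
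\begin{equation}\label{eq:Zp}
 D_\partial\psi_Z=D_Zp+O(T^{-\sigma})p,\qquad D_{\db}\psi_Z=D_Zq+O(T^{-\sigma})q .
\end{equation}
Apply \eqref{eq:boch} to \(D^J\psi_Z\) for \(|J|<n\). Commute by \eqref{eq:comm}, and estimate the products by \eqref{eq:tame} and \eqref{eq:sup}. This gives
\[
 P_n\lesssim T^2+T^{C\delta}\bigl(\|w|\psi_Z|_{n-1}\|+T^{-\sigma}P_{n-1}\bigr)\lesssim T^{33/16+C\delta}+T^{-\sigma+C\delta}P_{n-1}.
\]
As \(P_0\lesssim T^2\), induction yields \(P_N\lesssim T^{33/16+C\delta}\), and \eqref{eq:ptop} follows.

\step{Cubic terms.}
Apply \eqref{eq:tame} with \(\Omega_0=w^{-1}\le T\) and with the weights \(T^{-\sigma+2\delta}\), \(T^{2\delta}w\) and \(\eps_1T^{-1+\delta}\) for the three factors. Up to \(T^{C\delta}\), the three terms on its right side are bounded by
\[
 \eps_1T^{-1+17/8},\qquad \eps_1T^{-\sigma+17/8},\qquad T^{-\sigma}M .
\]
The largest is \(T^{-13/16}M\). For the second bound in \eqref{eq:cubic}, use
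\[
 \sup_\tau\|\cT(\tau)\|_{L^2}^2\lesssim\|\cT\|^2+T\|\cT\|\|D_\tau\cT\|. \qedhere
\]
\end{proof}

\begin{proposition}[Pointwise bounds for derivatives]\label{prop:deriv}
For \(n\le n_0:=\lceil1/\delta\rceil\),
\begin{equation}\label{eq:deriv}
\begin{gathered}
 |q|_n+|D_zq|_n\lesssim\eps_1T^{C\delta}W,\qquad |\psi_\pm|_n\lesssim\frac{\eps_1T^{C\delta}}{\jb r\jb{\tau-r}},\\
 |p|_n\lesssim T^{C\delta}(\jb r^{-2}+W),\qquad |\psi_Z|_n\lesssim T^{-\sigma+C\delta}.
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{eq:deriv2}
 |U-Q|_3\lesssim T^{C\delta}\jb r^{-1},\qquad |D_Zp|\lesssim T^{-\sigma+C\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Sobolev embedding, \eqref{eq:B3} and \eqref{eq:ptop} give
\begin{equation}\label{eq:poly}
 |\Psi|_{N-3}\lesssim\eps_1T^C,\qquad |p|_{N-3}+|\psi_Z|_{N-3}\lesssim T^C .
\end{equation}
Also \(|D_zq|_{N-4}\lesssim T^\sigma|q|_{N-3}\). Interpolate with the bounds of order zero by \eqref{eq:LK}. The loss is \(T^{Cn_0/N}\), and we choose \(N\) so that it is at most \(T^{\delta/4}\). This proves \eqref{eq:deriv}.

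The ordinary derivatives \(Z^IU\) are polynomials in \(U\) and the \(D^J\psi_Z\), so \(|U-Q|_{n_0}\lesssim1\). Interpolation with \eqref{eq:close} gives the first bound in \eqref{eq:deriv2}.

Finally, \eqref{eq:Zp} reads \(\db\psi_Z=D_Zq+O(T^{-\sigma})q+\kappa q\psi_Z\) in a chart. The right side is \(O(T^{-1+C\delta})\), and its \(z\)-gradient is \(O(1)\). Its \(C^\delta\) norm in \(z\) is therefore \(O(T^{-1+C\delta})\). The Schauder estimate gives \(|\nabla\psi_Z|\lesssim T^{-\sigma+C\delta}\), and \eqref{eq:Zp} gives the bound for \(D_Zp\).
\end{proof}

\section{Nonlinear estimates at the top order}\label{sec:energy}

Throughout this section we stay on a slab \(\Sigma_T\) with \(\tau_0\le T\le T^*/2\).

\subsection{The commuted equations}

\begin{lemma}\label{lem:commuted}
For \(|I|\le N\),
\begin{equation}\label{eq:weylI}
\begin{aligned}
 (D_{e_\mp}+\tau^{-1})\psi^I_\pm-4D_\partial q^I&=A^I_\pm+O(T^{\sigma-2}|\Psi|_{|I|}),\\
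 D_{e_\pm}q^I-D_{\db}\psi^I_\pm&=B^I_\pm+O(T^{\sigma-2}|\Psi|_{|I|}).
\end{aligned}
\end{equation}
Here \(A^I_\pm\) and \(B^I_\pm\) are sums of cubic terms of order \(|I|-1\), and they vanish for \(|I|=0\). In \(A^I_\pm\), either \(\varphi'=q\) or \(\varphi,\varphi'\in\{\psi_+,\psi_-\}\). For \(|I|\le N-1\),
\begin{equation}\label{eq:qI}
 \sup_\tau\|D_eq^I(\tau)\|_{L^2}\lesssim M,\qquad \|(\Box_D+H)q^I\|\lesssim T^{-7/8+C\delta}M .
\end{equation}
\end{lemma}

\begin{proof}
\step{The first-order system.}
The fields \(\partial_y,\partial_1,\partial_2\) commute with all coefficients and vector fields in \eqref{eq:weyl}. Commutation with \(S\) reproduces the system. The same is true of \(\Theta\), because \([\Theta,\partial]=-i\partial\) and \([\Theta,\db]=i\db\) are compensated by the modification of \(D_\Theta\) on \(q\). The field \(\partial_\tau\) produces \(\tau^{-2}D_y\Psi\) and \(\tau^{-2}\psi_\pm\), which give the linear errors. All other terms are derivatives of \(F(Z,e_\mp)\psi_\pm\) and \(F(Z,\partial)q\) in the first equation, and of \(F(Z,e_\pm)q\) and \(F(Z,\db)\psi_\pm\) in the second. This proves \eqref{eq:weylI}.

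\step{First derivatives of \(q^I\).}
For \(e=\partial_\tau\) and \(e=\tau^{-1}\partial_y\), the first bound in \eqref{eq:qI} follows from \eqref{eq:B3}. The first equation in \eqref{eq:weylI} and \eqref{eq:cubic} then bound \(D_\partial q^I\), and \eqref{eq:boch} at fixed time bounds \(D_zq^I\). By \eqref{eq:comm}, we also obtain \(\||D_eq|_{N-1}\|\lesssim M\).

\step{The second-order equation.}
The curvature terms in \([D_Z,D_e^2]\) are \(2F(Z,e)D_e+e(F(Z,e))\). By \eqref{eq:struct}, the function \(e(F(Z,e))\) is the sum of a product \(D_e\psi_Z*\psi_e\) and a product \(\psi_Z*D_e\psi_e\). In the first, \(D_e\psi_Z=D_Z\psi_e+\psi_{[e,Z]}\). In the second, the signed sum of the \(D_e\psi_e\) over the frame is \(-\tau^{-1}\psi_{\partial_\tau}\), by the wave map equation. Therefore \([D_Z,\Box_D+H]\eta\) consists of
\begin{itemize}
\item a constant multiple of \((\Box_D+H)\eta\), when \(Z=T^{-\sigma}S\);
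\item a linear term \(O(T^{2\sigma-3}|\eta|_2)\), when \(Z=\partial_\tau\);
\item bounded multiples of \(c\eta\) and \(cD_e\eta\), where \(c\) is one of
\[
 F(Z,e),\qquad D_Z\psi_e*\psi_{e'},\qquad T^{-\sigma}\psi_e*\psi_{e'} .
\]
\end{itemize}
By Proposition~\ref{prop:deriv}, \eqref{eq:ptop} and \eqref{eq:tame}, these coefficients satisfy
\[
 |c|\lesssim T^{-\sigma+C\delta},\qquad \||c|_{N-1}\|\lesssim T^{17/8+C\delta}.
\]
Iterate the commutation, and move \(D_e\) to the right by \eqref{eq:comm}. The third group yields products of derivatives of one or two coefficients \(c\) with a derivative of \(q\) or \(D_eq\), of total order at most \(N-2\). Since \(|q|+|D_eq|\lesssim\eps_1T^{-1+C\delta}\), estimate \eqref{eq:tame} bounds them by
\[
 T^{C\delta}\bigl(T^{-\sigma}M+\eps_1T^{-1+17/8}\bigr)\lesssim T^{-7/8+C\delta}M .
\]
The linear terms contribute \(O(T^{-9/8}M)\). The derivatives of the right side of \eqref{eq:q} contribute \(O(T^{-1+C\delta}M)\), again by \eqref{eq:tame}.
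\end{proof}

\subsection{Local decay}

\begin{lemma}[Weak local decay]\label{lem:led}
If \(\eps_1\) is small, then \(\|w|q|_{N-1}\|\lesssim T^{-1/4}M\).
\end{lemma}

\begin{proof}
We may assume that \(T\) is large. Let \(\eta=q^I\) with \(|I|\le N-1\), and let \(R=T^{1/4}\). For a function \(f(\tau,y)\), write \([f]=T^{-2}\int_T^{2T}\!\int f\,\tau\,dy\,d\tau\).

\step{Skew-adjoint multipliers.}
Let \(\cM(\tau,y)\) be a skew-adjoint operator acting in \(z\), and suppose that
\[
 \sup_\tau\|\cM\eta\|_{L^2}\lesssim RM,\qquad \|[D_{e_\pm},\cM]\eta\|\lesssim RT^{-1+C\delta}M .
\]
Integrate by parts in \(\tau\) and \(y\) in \(\re[(\Box_D\eta,\cM\eta)]\). The terms \(\re(D_e\eta,\cM D_e\eta)\) vanish. By \eqref{eq:qI}, the boundary terms are \(O(RT^{-1}M^2)\) and the commutator terms are \(O(RT^{-1+C\delta}M^2)\). The second bound in \eqref{eq:qI} now gives
\begin{equation}\label{eq:skew}
 |\re[(H\eta,\cM\eta)]|\lesssim RT^{-7/8+C\delta}M^2\lesssim T^{-1/2}M^2 .
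\end{equation}

\step{The virial identity.}
Let \(\phi\) be smooth and nondecreasing, with \(\phi(\rho)=\rho\) on \([0,1]\) and \(\phi\) constant for \(\rho\ge3\). Take
\[
 X=R\,\phi(r/R)\frac zr,\qquad \cM=D_X+\tfrac12\dv X .
\]
Then \([D_{e_\pm},\cM]=F(e_\pm,X)\), so \eqref{eq:skew} applies. Integration by parts in \(z\) gives
\begin{align*}
 \re(H\eta,\cM\eta)=\re\int\Bigl(&\partial_jX^k\jb{D_j\eta,D_k\eta}-\tfrac14(\Delta\dv X)|\eta|^2\\
 &+\jb{D_j\eta,F(\partial_j,X)\eta}+|p|^2\jb{\eta,\cM\eta}\Bigr)dz .
\end{align*}
The matrix \(\partial_jX^k\) is nonnegative, and it is the identity for \(r\le R\). By \eqref{eq:sup}, the other terms are bounded by \(C(\jb r^{-3}+R^{-2})|\eta|(|\eta|+|D_z\eta|)\). We also have the Hardy inequality
\[
 \int_{r\le R}\jb r^{-5/2}|\eta|^2\lesssim\int_{r\le R}|D_z\eta|^2+\int_{r\le1}|\eta|^2 .
\]
It absorbs the errors on \(L\le r\le R\) when \(L\) is a large fixed number. Hence
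\begin{equation}\label{eq:vir}
 \mathcal X:=\Bigl[\int_{r\le R}\bigl(|D_z\eta|^2+\jb r^{-5/2}|\eta|^2\bigr)dz\Bigr]\le C_2\Bigl[\int_{r\le L}|\eta|^2dz\Bigr]+CT^{-1/2}M^2,
\end{equation}
with \(C_2\) and \(L\) independent of \(T\) and \(\eps_1\).

\step{The finite-rank correction.}
Identify \(Q^*T\mathbb S^2\) with \(U^*T\mathbb S^2\) by parallel transport along the short geodesic from \(Q\) to \(U\). In a direction \(V\), the two connections differ by \(O(|U-Q|(|VU|+|VQ|))\). By \eqref{eq:close}, this is \(O(\eps_1\jb r^{-2})\) for \(V=\partial_j\) and \(r\le R\), and it is \(O(T^{-1+\delta})\) for \(V=e_\pm\). The operator \(\cA\) of Lemma~\ref{lem:HQ} therefore satisfies \eqref{eq:skew}, with a constant depending on \(\theta\).

Apply that lemma to \(\eta\) multiplied by a cutoff that equals \(1\) for \(r\le R/2\) and vanishes for \(r\ge R\). The range of \(\cA\) consists of smooth sections supported in a fixed compact set, so \eqref{eq:close} gives
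\[
 |[((H_Q-H)\eta,\cA\eta)]|\le C_\theta\eps_1\mathcal X .
\]
We obtain
\[
 \Bigl[\int_{r\le L}|\eta|^2dz\Bigr]\le(C\theta+C_\theta\eps_1)\mathcal X+C_\theta T^{-1/2}M^2 .
\]
Choose \(\theta\) and then \(\eps_1\) so that the first term is absorbed in \eqref{eq:vir}. Then \(\mathcal X\lesssim T^{-1/2}M^2\). For \(r\ge R\) we have \(w\lesssim T^{-1/2}\), which completes the proof.
\end{proof}

\subsection{The energy inequality}

\begin{proposition}\label{prop:energy}
For \(\tau\in[T,2T]\),
\[
 E_T(\tau)^2\le E_T(T)^2+CT^{-1/32}M^2 .
\]
\end{proposition}

\begin{proof}
Pair the equations \eqref{eq:weylI} with \(2\psi^I_\pm\) and \(8q^I\), and add. The \(z\)-derivatives combine to \(8\re\partial\jb{q^I,\psi^I_\pm}\), which integrates to zero, as do the \(y\)-derivatives. The terms \(\tau^{-1}|\psi_\pm^I|^2\) have a favorable sign. The linear errors contribute \(O(T^{\sigma-1}M^2)\).

\step{The terms \(A^I_\pm\).}
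Use \eqref{eq:tame} with the weight \(\eps_1T^\delta W\) for \(q\), and note that \(wW\lesssim T^{-2}\). By the structure of \(A^I_\pm\) and Lemma~\ref{lem:led},
\[
 \|A^I_\pm\|\lesssim T^{C\delta}\bigl(T^{-\sigma}\|w|q|_{N-1}\|+T^{-\sigma-1+1/8}M\bigr)\lesssim T^{-19/16+C\delta}M .
\]
Their contribution is \(O(T^{-3/16+C\delta}M^2)\).

\step{The terms \(B^I_\pm\).}
Write \(q^I\) as a derivative along some \(Z\in\cZ_T\) of \(q^{I'}\), where \(|I'|\le N-1\), and integrate by parts along \(Z\). We have \(|\dv Z|\lesssim1\) and \(|Z\tau|\lesssim T^{1/16}\). By \eqref{eq:cubic} and Lemma~\ref{lem:led}, the contribution is at most a constant times
\[
 T\,\|w^{-1}|B_\pm^I|_1\|\,\|wq^{I'}\|+T^{1/16}M\sup_\tau\|B^I_\pm(\tau)\|_{L^2}\lesssim T^{-1/16+C\delta}M^2 . \qedhere
\]
\end{proof}

\section{Bootstrap improvement and global existence}\label{sec:close}

Let \(\chi_0(t)\) be a smooth function that vanishes for \(t\le t_0\) and equals \(1\) for \(t\ge t_0+1\). In the chart centered at \(Q(\infty)\), set
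\[
 g=\chi_0(t)\chi(r)\,q,\qquad \cR=\Box g,\qquad m(\alpha,\beta)=\int_{\R^2}\cR\,dz .
\]
The functions \(g\) and \(\cR\) are supported in \(\cK\). For \(t\ge t_0+1\), equation \eqref{eq:chart} gives
\[
 \cR=4\chi\db\cN-2\nabla\chi\cdot\nabla q-(\Delta\chi)q .
\]

\begin{lemma}[Estimates for the remainder]\label{lem:R}
For \(\tau\le T^*\),
\begin{align}
 |\cR|_2&\lesssim\eps_1\tau^{C\delta}\jb r^{-3}\jb{\tau-r}^{-2},\label{eq:R1}\\
 |\cR|&\lesssim\eps_1\tau^{C\delta}\jb r^{-33/16}W,\label{eq:R2}\\
 |\cR|&\lesssim\eps_1\jb r^{-3}\tau^{-2}\omega\qquad\text{for }r\le\tau^\gamma,\label{eq:R3}\\
 |\cN|&\lesssim\eps_1r^{-5/2}\jb{\tau-r}^{-2}\qquad\text{for }r\ge1.\label{eq:R4}
\end{align}
\end{lemma}

\begin{proof}
\step{Direct bounds.}
For \(r\ge1\), estimate \eqref{eq:deriv2} gives \(|\zeta|_3+|\kappa|_3\lesssim\tau^{C\delta}/r\). Up to order three, ordinary and covariant \(\cZ_T\)-derivatives in the chart thus obey the same bounds. The formula for \(\db\cN\) in \eqref{eq:chart} gives
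\begin{equation}\label{eq:dN}
 |\db\cN|\lesssim|\nabla\zeta|\bigl(|\psi_+\psi_-|+|p||q|\bigr)+|\kappa|\Bigl(|\nabla\zeta||\nabla q|+\sum_\pm|\psi_\pm||e_\mp q|\Bigr).
\end{equation}
Inserting \eqref{eq:deriv} in that formula and its first two derivatives proves \eqref{eq:R1}. This implies \eqref{eq:R2} for \(r\le\tau/2\). It also shows that \(|\cN|\lesssim\eps_1\tau^{C\delta}r^{-3}\jb{\tau-r}^{-2}\), which gives \eqref{eq:R4} for \(r\ge\tau^\gamma\).

For \(r\le\tau^\gamma\), estimate \eqref{eq:close} gives \(|\kappa|\lesssim r^{-1}\) and \(|\nabla\zeta|\lesssim r^{-2}\). Then \eqref{eq:B2} and \eqref{eq:psi} yield \eqref{eq:R3} and the rest of \eqref{eq:R4}. Here the last term in \eqref{eq:dN} is only \(O(\eps_1\tau^{-3+C\delta})\).

\step{The null structure for \(r\ge\tau/2\).}
Let \(|ef|\) be the sum of the absolute values of the frame derivatives of \(f\), and let \(|Vf|=|Sf|+|\partial_yf|+|\Theta f|\). The identity \(\partial_\tau=\tau^{-1}(S-r\partial_r)\) gives the usual null-form estimate \cite{Kl}
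\[
 |Q_0(f,h)|\lesssim\tau^{-1}\bigl(|Vf||eh|+|ef||Vh|+\jb{\tau-r}|ef||eh|\bigr).
\]
Put \(f=\zeta-\zeta_Q\). By \eqref{eq:close}, \eqref{eq:deriv} and \eqref{eq:deriv2}, we have, up to factors \(\tau^{C\delta}\),
\[
 |e\zeta|\lesssim W,\qquad |ef|+|eq|\lesssim\eps_1W,\qquad |V\zeta|+|Vf|\lesssim\tau^{\sigma-1},\qquad |Vq|\lesssim\eps_1\tau^\sigma W .
\]
Since \(Q_0(\zeta,\zeta)=Q_0(f,f)-\zeta_Q'q\), both null forms in \eqref{eq:chart} are \(O(\eps_1\tau^{\sigma-2+C\delta}W)\). Their coefficients are \(O(\tau^{-1+C\delta})\), and \(\sigma-3=-\frac{33}{16}\). This proves \eqref{eq:R2}.
\end{proof}

\begin{lemma}[The field at the edge of the near region]\label{lem:edge}
For \(2\tau_0\le\tau\le T^*\) and \(r=2\tau^\gamma\),
\[
 |q|\lesssim\eps_1s^{1/2}\tau^{-2}\omega .
\]
\end{lemma}

\begin{proof}
\step{An expansion of \(g\).}
Fix \((\alpha,\beta)\) and a point \(z\) with \(r\le2\tau^\gamma\). Split the integrals over \(z'\) in \eqref{eq:kirch} and in the definition of \(m\) at the fixed radius \(r'=\tau^\gamma\).

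By \eqref{eq:R2}, the outer part of \(\cR\) is bounded at all earlier points by
\[
 C\eps_1\tau^{C\delta-\gamma/32}\jb{r'}^{-65/32}W .
\]
Thus the outer part of \(m\) is \(O(\eps_1\tau^{C\delta-\gamma/32}/(\alpha'\beta'))\). By \eqref{eq:R1}, its \(Y\)-derivatives are \(O(\eps_1\tau^{C}/(\alpha'\beta'))\). Estimates \eqref{eq:green} and \eqref{eq:log2} show that the outer contributions to \(g\), \(m\) and \(\Lambda m\) are \(O(\eps_1\tau^{-2-c})\), where \(c=10^{-4}\).

For the inner part we apply \eqref{eq:log1} at each \(z'\), with \(d=|z-z'|\le3\tau^\gamma\). Since \(\tau\partial_\tau=S-z\cdot\nabla\), estimate \eqref{eq:R1} allows \(B'=C\eps_1\tau^{\sigma+C\delta}\). After integration in \(z'\), the error is \(O(\eps_1\tau^{-3+\sigma+3\gamma+C\delta})\), which is also \(O(\eps_1\tau^{-2-c})\). Therefore
\begin{equation}\label{eq:exp}
 4\pi g(\alpha,\beta,z)=\Lambda m-\int_{r'\le\tau^\gamma}\bigl(\log|z-z'|^2+2c_E\bigr)\cR(\alpha,\beta,z')\,dz'+O(\eps_1\tau^{-2-c}).
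\end{equation}

\step{The bound for \(m\).}
The function \(g\) vanishes at \(z=0\). Hence \eqref{eq:exp} and \eqref{eq:R3} give
\begin{equation}\label{eq:Lm}
 |\Lambda m|\lesssim\eps_1\tau^{-2}\omega .
\end{equation}
For \(\tau\le2\tau_0\), this bound follows directly from \eqref{eq:log2}. Next, \(\tau\partial_\tau m=\int(S+2)\cR\,dz\). So \eqref{eq:R1} gives \(|Y^jm|\lesssim\eps_1\tau^{-2+j\sigma+C\delta}\) for \(j\le2\). Lemma~\ref{lem:log}(ii) applies and yields
\begin{equation}\label{eq:m}
 |m|\lesssim\eps_1s^{-1/2}\tau^{-2}\omega .
\end{equation}

\step{Conclusion.}
For \(r=2\tau^\gamma\) and \(r'\le\tau^\gamma\), we have \(\log|z-z'|=\log r+O(1)\). Then \eqref{eq:exp}, \eqref{eq:R3} and \eqref{eq:Lm} give
\[
 4\pi g=-2m\log r+O(\eps_1\tau^{-2}\omega).
\]
Now use \eqref{eq:m}.
\end{proof}

\begin{proposition}[Bootstrap improvement]\label{prop:improve}
There are \(T_0\), \(C_1\) and \(\eps_0\), independent of \(T^*\), such that for \(\eps\le\eps_0\) the assumptions \eqref{eq:B1}--\eqref{eq:B3} imply the same bounds with the right sides divided by two. In addition,
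\begin{equation}\label{eq:qfinal}
 |q|\lesssim\eps_1s^2W .
\end{equation}
\end{proposition}

\begin{proof}
\step{The near region.}
Fix \((\alpha,\beta)\) and consider the disc \(r\le2\tau^\gamma\). We have \(\tau^2\Box_D=(D_S-z\cdot D_z)^2-D_y^2\), so \eqref{eq:deriv} gives
\[
 |\Box_Dq|\lesssim\eps_1\tau^{-4+2\sigma+C\delta}\jb r^2\lesssim\eps_1\tau^{-1/20}\jb r^{-3}\tau^{-2}\omega .
\]
We bound the right side of \eqref{eq:q} by \eqref{eq:B1}, \eqref{eq:psi} and \eqref{eq:close}. Kato's inequality then yields, in the sense of distributions,
\[
 (-\Delta+|p|^2)|q|\le|Hq|\lesssim\eps_1(\eps_1+\tau^{-1/20})\jb r^{-3}\tau^{-2}\omega .
\]
By \eqref{eq:close}, \(|p|^2\) dominates a fixed function \(V_0\) as in Lemma~\ref{lem:HQ}(ii). The corresponding barrier \(h\) is comparable to \(s\) on the boundary of the disc. Lemma~\ref{lem:edge} and the maximum principle give
\[
 |q|\lesssim\eps_1(\eps_1+s^{-1/2})\log(2+r)\,\tau^{-2}\omega .
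\]
In a chart, \eqref{eq:chart} and \eqref{eq:dN} show that
\[
 |\Delta q|\lesssim\jb r^{-2}|\nabla q|+\jb r^{-4}|q|+\eps_1(\eps_1+\tau^{-1/20})\jb r^{-3}\tau^{-2}\omega .
\]
The interior gradient estimate on discs of radius comparable to \(\jb r\) now gives, for \(r\le\tau^\gamma\),
\begin{equation}\label{eq:imp1}
 |q|+\jb r|D_zq|\lesssim\eps_1(\eps_1+s^{-1/2})\log(2+r)\,\tau^{-2}\omega .
\end{equation}

\step{Global bounds for \(q\).}
Estimates \eqref{eq:R2} and \eqref{eq:R3} imply \(|\cR|\lesssim\eps_1\jb r^{-2}W\). So \eqref{eq:qfinal} follows from \eqref{eq:green2} for \(r\ge2\), and from \eqref{eq:B2} for \(r\le2\). Interpolating \eqref{eq:qfinal} with \eqref{eq:poly} gives \(|q|_2\lesssim\eps_1s^2\tau^{\delta/4}W\). For \(r\ge3\) we have \(\Delta q=\Box_2q-\cR\) and \(|\Box_2q|\lesssim|q|_2\). The gradient estimate on unit discs, together with \eqref{eq:B2} for \(r\le4\), yields
\begin{equation}\label{eq:imp2}
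 |q|+|D_zq|\lesssim\eps_1s^2\tau^{\delta/4}W .
\end{equation}

\step{Global bounds for \(\psi_\pm\).}
For \(r\ge3\), equation \eqref{eq:chart} gives
\[
 \partial_\beta(\chi_0\zeta_\alpha)=\partial g+\chi_0\cN+(\partial_\beta\chi_0)\zeta_\alpha .
\]
Integrate in \(\beta\) and multiply by \(\alpha/\tau\). By \eqref{eq:green2}, the first term contributes \(O(\eps_1s^2\jb r^{-1}\jb{\tau-r}^{-1})\). By \eqref{eq:R4}, the second contributes at most a constant times
\[
 \frac{\eps_1}{\tau r^{5/2}}\int_r^\tau\frac{\tau'\,d\tau'}{\jb{\tau'-r}^2}\lesssim\frac{\eps_1s}{r\tau}.
\]
The third contributes \(O(\eps/\tau)\), and it vanishes unless \(\alpha+r\lesssim1\). We argue symmetrically for \(\psi_+\), and use \eqref{eq:psi} for \(r\le3\). This gives
\begin{equation}\label{eq:imp3}
 |\psi_\pm|\lesssim\frac{\eps_1s^2}{\jb r\jb{\tau-r}} .
\end{equation}

\step{The energy.}
For \(T\ge2\tau_0\) we have \(E_T(T)\le E_{T/2}(T)\le M/4\). Proposition~\ref{prop:energy} gives
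\begin{equation}\label{eq:imp4}
 E_T(\tau)^2\le\bigl(\tfrac1{16}+CT^{-1/32}\bigr)M^2 .
\end{equation}

\step{Choice of constants.}
The constants in \eqref{eq:close} and \eqref{eq:imp1}--\eqref{eq:imp4} do not depend on \(C_1\). We can therefore fix \(T_0\ge2\tau_0\) so that, for small \(\eps_1\), these estimates give the improved bounds whenever \(\tau\ge T_0\) and \(T\ge T_0\). The set \(\cK\cap\{\tau\le4T_0\}\) is compact. By Cauchy stability, the improved bounds hold on it if \(C_1\) is large in terms of \(T_0\) and \(\eps\) is small. Finally, choose \(\eps_0\) so that \(C_1\eps_0\) meets all the smallness conditions imposed on \(\eps_1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{Global existence.}
The bootstrap assumptions hold for \(T^*=4T_0\). As long as they hold, \(U\) is bounded in \(C^1\) on the compact set \(\cK\cap\{t\ge t_0,\ \tau\le T^*\}\). The usual continuation criterion for semilinear wave equations then extends the smooth solution to larger \(\tau\). By Proposition~\ref{prop:improve} and continuity, the assumptions persist for all \(T^*\). Together with \(U=Q\) outside \(\cK\), this gives a smooth solution for all \(t\ge t_0\). Time reversal gives the solution for \(t\le t_0\). Uniqueness follows from the local theory.

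\step{Proof of \eqref{eq:main1} and \eqref{eq:main2}.}
The bounds for \(U-Q\) and \(\nabla(U-Q)\) are contained in \eqref{eq:close}. For \(r\le\tau^\gamma\), estimate \eqref{eq:psi} gives \(|\psi_\alpha|\lesssim\eps\). For \(r\ge\tau^\gamma\), we use \eqref{eq:B1} and \(\tau^2-r^2\ge t\ge\beta/2\) to get
\[
 |\psi_\alpha|\lesssim\frac{\eps\beta\tau^\delta}{\jb r(\tau^2-r^2)}\lesssim\eps .
\]
The same holds for \(\psi_\beta\). Estimate \eqref{eq:main2} follows from \eqref{eq:qfinal}, since \(W\lesssim1/t\) on \(\cK\).

\step{The asymptotic state.}
Let \(\alpha\ge1\) and \(\beta'\ge\beta\ge1\), with \(\alpha+\beta\ge2t_0\). On the part of the segment from \((\alpha,\beta,z)\) to \((\alpha,\beta',z)\) where \(r\le\tau/2\), we integrate \eqref{eq:psi}. On the remaining part, \eqref{eq:close} gives \(|U-Q|\lesssim\eps\tau^{-1/2}\le\eps\beta^{-1/4}\). Thus
\begin{equation}\label{eq:cauchy}
 \sup_z|U(\alpha,\beta',z)-U(\alpha,\beta,z)|\lesssim\eps\jb{\log\beta}^{-1/4}.
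\end{equation}
For \(\alpha\le1\) we have \(U=Q\). Hence \(U\) converges uniformly, as \(\beta\to\infty\), to a continuous map \(Q_+(\alpha,z)\).

Since \(q\to0\) uniformly, \(Q_+(\alpha,\cdot)\) is holomorphic. By \eqref{eq:close}, it is within \(C\eps\jb r^{-1}\) of \(Q\). It is therefore a rational map with the same degree as \(Q\). For \(x\ge0\) we have \(\beta\ge t\), so \eqref{eq:cauchy} gives \eqref{eq:main3}. Exchanging \(\alpha\) and \(\beta\) gives \(Q_-\).

Finally, \eqref{eq:cauchy} and its counterpart in \(\alpha\) show that \(U\) has a uniform limit \(Q_\infty(z)\) as \(\min(\alpha,\beta)\to\infty\). This limit is again rational, and it is the limit of both families \(Q_\pm\). Undoing the scaling and the time translation of Section~\ref{sec:pre} completes the proof.
\end{proof}

\end{document}
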